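\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Had}{\mathcal{H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Rm}{Rm}

\begin{document}

\title{A sharp Dvoretzky theorem in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which hyperbolic spaces can be found in a Hadamard manifold $X$ of dimension $n$ and curvature between $-b^2$ and $-1$. Let $2\le k\le n/2$. We show that every such $X$ has a convex subset at finite Gromov--Hausdorff distance from a rescaled $\HH^k$ if and only if $(k-1)b<n-1$. We show that every such $X$ contains a quasi-isometric copy of $\HH^k$ if and only if $(k-2)b<n-2$. In particular, in every dimension $n\ge4$ there is a pinched Hadamard manifold with no quasi-isometric copy of $\HH^3$. The method also embeds in $X$ every hyperbolic group of conformal dimension less than $\min\{1+(n-2)/b,\,(n-1)/2\}$.
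\end{abstract}

\maketitle

\section*{Introduction}

Rivin's study \cite{Riv} of convex sets of finite volume in $\HH^n$ grew out of a question of Benjamini and Avni, who asked for a hyperbolic counterpart of Dvoretzky's theorem. That theorem \cite{Dv,Mil} can be read in two ways. It says that every convex body has an almost round central section. It also says that the most symmetric normed space sits almost isometrically in every normed space of large enough dimension.

In $\HH^n$ the first reading survives only on small scales. It holds for bodies of radius up to about $(\log n)/k$, and it fails completely beyond radius $\frac52\log n+2$ (Proposition \ref{sections}). This paper is about the second reading. The part of Euclidean space is played by $\HH^k$, and that of the normed spaces by the class $\Had(n,b)$ of complete simply connected $n$-manifolds with sectional curvature in $[-b^2,-1]$.

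Let $2\le k\le n/2$. We show that \emph{every $X\in\Had(n,b)$ has a closed convex subset at finite Gromov--Hausdorff distance from a rescaled $\HH^k$ if and only if}
\[
(k-1)\,b<n-1 .
\]
Allowing multiplicative distortion changes the answer: \emph{every $X\in\Had(n,b)$ contains a quasi-isometrically embedded $\HH^k$ if and only if}
\[
(k-2)\,b<n-2 .
\]
For $b\ge3$ and $n\ge4$ this solves the quasi-isometric problem for all $k$: the largest dimension that can be guaranteed is exactly $\lceil (n-2)/b\rceil+1$. For $n/2<k<n$ both inequalities are still necessary, but we do not know whether they suffice. As in Milman's form of Dvoretzky's theorem, the dimension comes from the ratio of a mean to a maximum. Here these are the mean and the largest principal curvature of large spheres.

The closest earlier result is the theorem of Bonk and Kleiner \cite{BK} that $\HH^2$ embeds quasi-isometrically in every hyperbolic group which is not virtually free (see also \cite{MS}). Its proof produces quasi-arcs in the boundary, and is special to $k=2$. For $k\ge3$ there are embeddings into products \cite{BF,FS}, but we know of no earlier result valid for all pinched manifolds. Our examples show that for $k\ge 3$, unlike $k=2$, no result of this kind can be independent of the pinching. Bonk and Schramm \cite{BS}, using Assouad's theorem \cite{As}, embed every hyperbolic group in some $\HH^n$; we extend this to targets of variable curvature. Our second inequality can be written $k-1<1+(n-2)/b$, and the right side is Pansu's pinching exponent for torsion in $L^p$-cohomology of degree two \cite{Pa2}.

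The idea of the proof is as follows. We map $\mathbb S^{k-1}$ to the sphere of radius $t$ in $X$, and let $t$ grow. The source is cut into cells whose images have size at most one. To maintain this, the cells have to shrink at a rate slightly above the largest principal curvature of the sphere. If the volume of the sphere grows faster than the number of cells, then random perturbations keep the number of cells over each point bounded. From time to time, a general position argument pulls the overlapping cells apart. The local lemma was used for Assouad embeddings by Naor and Neiman \cite{NN}. The plan of first bounding multiplicities and then separating at a finer scale is that of Gromov and Guth \cite{GG}. The obstruction in our examples is a length--area argument of the kind used by Pansu \cite{Pa1} and Tyson \cite{Ty}.

The paper is arranged as follows.

In Section \ref{boundaries} we collect the facts about ideal boundaries that we need.

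In Section \ref{klein} we use the Klein model to deal with central sections of convex bodies in $\HH^n$.

In Section \ref{spheres} we describe the geometry of large spheres in $X$.

In Section \ref{random} we set up the random perturbations, and in Section \ref{twolemmas} we prove our two main tools, the Spreading Lemma and the Separation Lemma.

In Section \ref{apps} we construct the embeddings. The main results are Theorems \ref{rough} and \ref{quasi}.

In Section \ref{estimates} we record three technical estimates.

In Section \ref{examples} we give explicit manifolds which show that both inequalities are sharp, including the cases of equality (Theorem \ref{sharp}).

\subsection{Notation}
We write $\HH^k_a$ for hyperbolic space of curvature $-a^2$. A \emph{rough isometric embedding} is a map which preserves distances up to a bounded additive error. Distance is written $\dist$ in a manifold and $|x-y|$ in an abstract metric space. The curvature tensor is $\Rm$. The letters $C$ and $c$ denote positive constants which may change from line to line.

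\section{Ideal boundaries}\label{boundaries}

Let $W$ be a proper geodesic Gromov hyperbolic space with base point $o$, and let $(\xi|\eta)$ be the Gromov product on $\partial W$. A visual metric on $\partial W$ is one comparable to a positive power of $e^{-(\xi|\eta)}$. The space $W$ is \emph{visual} if every point is within bounded distance of a ray from $o$. The manifolds in $\Had(n,b)$ and the Cayley graphs of infinite hyperbolic groups are visual. On $\partial\HH^k_a=\mathbb S^{k-1}$ we have
\begin{equation}\label{model}
(\xi|\eta)=-\tfrac1a\log|\xi-\eta|+O(1).
\end{equation}

An embedding $F$ of metric spaces is a \emph{power quasisymmetry} if, for some $C$ and $\alpha\in(0,1]$ and all distinct $x,y,z$,
\[
\frac{|Fx-Fy|}{|Fx-Fz|}\le C\max(u^\alpha,u^{1/\alpha}),\qquad u=\frac{|x-y|}{|x-z|}.
\]
This class is closed under composition and inversion. On $\partial W$ the condition can be tested with $e^{-(\xi|\eta)}$ in place of a visual metric.

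\begin{theorem}[{\cite[\S\S6--8]{BS}, \cite[Chapters 5 and 7]{BuS}}]\label{extension}
Let $W$ and $X$ be visual proper geodesic hyperbolic spaces.
\begin{enumerate}
\item There is a quasi-isometric embedding $W\to X$ if and only if there is a power quasisymmetric embedding $\partial W\to\partial X$.
\item There is a rough isometric embedding $W\to X$ if and only if there is an embedding $\partial W\to\partial X$ which preserves Gromov products up to a bounded additive error.
\end{enumerate}
\end{theorem}

A metric space is \emph{$s$-homogeneous} if, for all $r\le R$, an $r$-separated subset of a ball of radius $R$ has at most $C(R/r)^s$ points. Ahlfors $s$-regular spaces, such as $\mathbb S^s$, have this property. The \emph{conformal dimension} of a non-elementary hyperbolic group $\Gamma$ is the infimum of the $s$ for which $\partial\Gamma$ is quasisymmetric to an Ahlfors $s$-regular space. Since $\partial\Gamma$ is uniformly perfect, such a quasisymmetry is a power quasisymmetry \cite[Chapter 11]{He}.

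\section{Central sections in the Klein model}\label{klein}

This section is not used later. It explains why a large scale Dvoretzky theorem cannot be about planes through a given point of $\HH^n$.

\begin{proposition}\label{sections}
Let $p\in\HH^n$ and $2\le k\le n$.
\begin{enumerate}
\item Let $K\subset B(p,R)$ be a convex body with $p$ in its interior, and let $0<\epsilon<1/2$. If $n\ge (C_0e^{2R}/\epsilon)^{k/2+1}$, where $C_0$ is an absolute constant, then there are a $k$-plane $\Pi\ni p$ and an $r>0$ with $\Pi\cap B(p,r)\subset\Pi\cap K\subset B(p,r+\epsilon)$.
\item If $R'>R\ge\frac52\log n+2$, there is a convex body $K$ between $B(p,R)$ and $B(p,R')$ such that every $2$-plane through $p$ meets $\partial K$ both at distance $R$ and at distance $R'$ from $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
In the Klein model centered at $p$, the ball $B(p,r)$ is the Euclidean ball of radius $\tanh r$.

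(1) By Klartag and Moshe \cite[Theorem 1.2]{KM}, if $n\ge(C_0/\epsilon')^{k/2+1}$, then $K$ has a central $k$-dimensional section lying between two Euclidean balls centered at the origin, with ratio of radii $1+\epsilon'$. Take $\epsilon'=\epsilon e^{-2R}$, and note that $\tanh^{-1}$ is $e^{2R}$-Lipschitz on $[0,\tanh R]$.

(2) A central plane section of the cube is a polygon with at most $2n$ sides. So on each great circle the maximum of $\|z\|_\infty$ is at least $1/\cos(\pi/2n)\ge1+n^{-2}$ times the minimum, and the two differ by at least $h=n^{-5/2}$. Hence every great circle meets both of the sets
\[
U=\{z\in\mathbb S^{n-1}:\|z\|_\infty\in h\mathbb Z\},\qquad
V=\{z\in\mathbb S^{n-1}:\|z\|_\infty\in h(\mathbb Z+\tfrac12)\}.
\]
Let $K$ be the convex hull of $B(p,R)$ and $(\tanh R')U$. For $u\in U$ and $v\in V$ we have $u\cdot v\le1-h^2/8\le\tanh R$. So $K$ lies in the half-space $x\cdot v\le\tanh R$, and $(\tanh R)v\in\partial K$.
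\end{proof}

\section{Geometry of spheres}\label{spheres}

Fix $X\in\Had(n,b)$ with $n\ge3$, and a point $o\in X$. Let $Z$ be the unit sphere of $T_oX$, identified with $\partial X$, and let $\gamma_z$ be the ray in the direction $z$. For $t\ge1$, the map $z\mapsto\gamma_z(t)$ identifies $Z$ with the sphere of radius $t$. This gives $Z$ a Riemannian metric $g_t$, with distance $d_t$, closed balls $B_t(z,r)$ and volume $\vol_t$. The shape operator $S=S(z,t)$ satisfies
\[
\coth t\le S\le b\coth bt,\qquad \partial_tg_t=2g_t(S\cdot,\cdot),\qquad \partial_t\vol_t=(\tr S)\vol_t .
\]
In particular
\begin{equation}\label{expand}
e^{u-t}d_t\le d_u\le e^{2b(u-t)}d_t\qquad(1\le t\le u).
\end{equation}
By the Gauss equation, the curvature of $g_t$ is bounded independently of $t$. So the Bishop--Gromov inequality gives, for $r\le R$:
\begin{equation}\label{bishop}
\begin{gathered}
\vol_tB_t(z,r)\le C_Rr^{n-1},\\
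\text{an $r$-separated subset of $B_t(z,R)$ has at most $C_Rr^{1-n}$ points.}
\end{gathered}
\end{equation}

\begin{lemma}\label{product}
Given $R,\delta>0$, there is a $C$ with the following properties. If $d_t(z,z')\le R$, then $(z|z')\ge t-C$. If $d_t(z,z')\ge\delta$, then $(z|z')\le t+C$.
\end{lemma}

\begin{proof}
The first claim holds because $(z|z')\ge t-\frac12\dist(\gamma_z(t),\gamma_{z'}(t))$. For the second, put $u=(z|z')$. By hyperbolicity, the segment from $\gamma_z(u)$ to $\gamma_{z'}(u)$ has length at most a constant $C'$. We may assume $u-C'\ge t$. Projecting the segment radially to the sphere of radius $u-C'$ gives $d_{u-C'}(z,z')\le C'$. By \eqref{expand}, $\delta e^{u-C'-t}\le C'$.
\end{proof}

\begin{definition}
Let $s>0$. A continuous function $a(z,t)$ is an \emph{$s$-rate} for $X$ if there are $A,\epsilon>0$ such that, for all large $t$ and all $z,z'\in Z$,
\[
\|S\|+\epsilon\le a\le A,\qquad \tr S\ge sa+\epsilon,\qquad |a(z,t)-a(z',t)|\le A\,d_t(z,z').
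\]
\end{definition}

Since all principal curvatures are at least $1$,
\begin{equation}\label{q}
q(X):=\liminf_{t\to\infty}\ \min_{z\in Z}\frac{\tr S(z,t)}{\|S(z,t)\|}\ \ge\ 1+\frac{n-2}{b}.
\end{equation}

\begin{lemma}\label{rates}
A constant $a$ with $b<a<(n-1)/s$ is an $s$-rate. If $\nabla\Rm$ is bounded and $s<q(X)$, then $\|S\|+\epsilon$ is an $s$-rate for all small $\epsilon>0$.
\end{lemma}

\begin{proof}
The only point which is not immediate is the Lipschitz bound for $\|S\|$. This is Lemma \ref{riccati}.
\end{proof}

\section{Random perturbations}\label{random}

In this section and the next we fix an $s$-rate $a$ for $X$, and a compact $s$-homogeneous metric space $Y$. All times are at least some large $t_0$. The constants $C,c$ depend only on $X,a,s$ and $Y$.

\begin{definition}
A \emph{state at time $t$} is a pair of maps $F\colon Y\to Z$ and $r\colon Y\to(0,\infty)$ such that
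\begin{equation}\label{state}
d_t(Fx,Fy)+|\log r(x)-\log r(y)|\le\frac{|x-y|}{r(x)}\quad\text{whenever }|x-y|\le r(x).
\end{equation}
Points $x,y$ are \emph{$r$-apart} if $|x-y|>\max(r(x),r(y))/100$. The \emph{load} of the state is the largest size of a set of pairwise $r$-apart points whose images under $F$ lie in one ball $B_t(z,1)$.
\end{definition}

Given a state, choose a maximal set $\{x_i\}$ of pairwise $r$-apart points. It is finite, because $r$ is continuous. Put $\rho_i=r(x_i)/100$. By maximality and \eqref{state}, the closed balls $Y_i=B(x_i,2\rho_i)$ cover $Y$. We call them \emph{cells}. Let
\[
\psi_i(y)=\max\bigl(0,\min(1,\,3-|y-x_i|/\rho_i)\bigr).
\]
This function is $1/\rho_i$-Lipschitz, equals $1$ on $Y_i$, and vanishes outside $Y_i'=B(x_i,3\rho_i)$. Call $i$ and $j$ \emph{neighbors} if $Y_i'$ meets $Y_j'$; we allow $i=j$. The following facts are consequences of \eqref{state}, the homogeneity of $Y$, and \eqref{bishop}.

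\begin{itemize}
\item[(F1)] On $Y_i'$ we have $|\log (r/r(x_i))|\le 3/100$ and $d_t(F,Fx_i)\le3/100$.
\item[(F2)] A ball $B(x,r(x))$ meets at most $C$ of the $Y_i'$. For these, $\rho_i\ge cr(x)$ and $d_t(Fx,Fx_i)\le2$. In particular, each $i$ has at most $C$ neighbors.
\item[(F3)] If the load is at most $M$, then a ball $B_t(z,R)$ contains $Fx_i$ for at most $C_RM$ indices $i$.
\end{itemize}

Write $p(y)=\gamma_{Fy}(t)\in X$. Choose independent random points $q_i\in X$, with $q_i$ uniformly distributed in the unit ball around $p(x_i)$. The \emph{perturbation} $G\colon Y\to Z$ sends $y$ to the direction, seen from $o$, of the point
\begin{equation}\label{perturb}
\exp_{p(y)}\Bigl(\sum_i\psi_i(y)\exp_{p(y)}^{-1}q_i\Bigr).
\end{equation}
The restriction of $G$ to $Y_i$ depends only on the $q_j$ for which $j$ is a neighbor of $i$.

\begin{lemma}\label{basic}
There is a constant $C_1$ such that, for every choice of the $q_i$,
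\[
d_t(Gx,Fx)\le C_1,\qquad d_t(Gx,Gy)\le C_1\frac{|x-y|}{r(x)}\quad\text{if }|x-y|\le r(x).
\]
If $y\in Y_i$, then conditionally on all $q_j$ with $j\ne i$, the law of $Gy$ is at most $C_1\vol_t$.
\end{lemma}

\begin{proof}
The Rauch and Hessian comparison theorems give three facts, with uniform constants. The map $(p,v)\mapsto\exp_pv$ has bounded derivative for bounded $|v|$. Each $\exp_p$ is bi-Lipschitz on bounded sets. The vector field $p\mapsto\exp_p^{-1}q$ has bounded covariant derivative at bounded distance from $q$.

By (F2), on $B(x,r(x))$ the sum in \eqref{perturb} has at most $C$ nonzero terms, and each is bounded. The functions $p$ and $\psi_i$ vary between $x$ and $y$ by at most $C|x-y|/r(x)$. So the point \eqref{perturb} is within $C$ of $p(y)$, and it also varies by at most $C|x-y|/r(x)$. If $y\in Y_i$, then $\psi_i(y)=1$. In that case \eqref{perturb} is a $C$-bi-Lipschitz function of $q_i$, and its conditional density in $X$ is bounded.

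Finally, by \eqref{expand}, radial projection from a shell $|\dist(o,\cdot)-t|\le C$ to $(Z,g_t)$ has bounded derivative. It also pushes the volume of the shell forward to at most a constant times $\vol_t$.
\end{proof}

We now let time pass. For $\tau>0$ put
\[
\theta(z)=\exp\Bigl(-\int_t^{t+\tau}a(z,u)\,du\Bigr),\qquad r'(y)=\theta(Gy)\,r(y).
\]
Then $e^{-A\tau}\le\theta\le e^{-\tau}$. By \eqref{expand} and the Lipschitz bound on $a$,
\begin{equation}\label{distortion}
|\log\theta(z)-\log\theta(z')|\le A\,d_{t+\tau}(z,z').
\end{equation}

\begin{lemma}\label{advance}
There is a $\tau_0\ge1$ such that, for all $\tau\ge\tau_0$ and every choice of the $q_i$, the pair $(G,r')$ is a state at time $t+\tau$. If $(F,r)$ has load at most $M$, then $(G,r')$ has load at most $Ce^{sA\tau}M$.
\end{lemma}

\begin{proof}
Let $\lambda=|x-y|/r'(x)\le1$ and $z=Gx$. Take a $g_t$-shortest path from $Gx$ to $Gy$, and let $\ell(u)$ be its $g_u$-length. Lemma \ref{basic} gives $\ell(t)\le C_1\theta(z)\lambda$. Along the path $\|S\|\le a(z,u)+A\ell(u)-\epsilon$, so
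\[
\ell\le\ell'\le\bigl(a(z,u)-\epsilon+A\ell\bigr)\ell .
\]
Suppose $\ell\le1$ on $[t,v]$, where $v\le t+\tau$. The left inequality gives $\int_t^v\ell\le1$. The right one then gives
\[
\ell(v)\le\ell(t)\,e^A\exp\int_t^{t+\tau}(a(z,u)-\epsilon)\,du\le C_1e^{A-\epsilon\tau}\lambda .
\]
For large $\tau$, both this bound and $\ell(t)$ are less than $1$. By continuity the bound holds at $v=t+\tau$. Together with \eqref{state} and \eqref{distortion} it yields
\[
d_{t+\tau}(Gx,Gy)+|\log r'(x)-\log r'(y)|\le\bigl((1+A)C_1e^{A-\epsilon\tau}+e^{-\tau}\bigr)\lambda .
\]
This is at most $\lambda$ when $\tau$ is large.

If $y\in Y_i$ and $Gy\in B_{t+\tau}(z,1)$, then $d_t(Fx_i,z)\le C_1+2$. By (F3) this happens for at most $CM$ cells. On $Y_i$ we have $r'\ge e^{-A\tau}\rho_i$, so each cell contains at most $Ce^{sA\tau}$ pairwise $r'$-apart points.
\end{proof}

\section{Spreading and separating}\label{twolemmas}

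\begin{lemma}[Spreading Lemma]\label{spread}
There are $\tau_1\ge\tau_0$ and $M_0$ with the following property. Let $M\ge M_0$, and let $(F,r)$ be a state at time $t$ of load at most $M$. Then for some choice of the $q_i$, the state $(G,r')$ at time $t+\tau_1$ has load at most $M/2$.
\end{lemma}

\begin{proof}
Let $\tau\ge\tau_0$, and let $\mathcal Z$ be a maximal $1$-separated subset of $(Z,d_{t+\tau})$. For $z\in\mathcal Z$, let $I(z)$ be the set of $i$ with $d_t(Fx_i,z)\le C_1+3$. By (F3), $|I(z)|\le CM$. For $i\in I(z)$, choose a maximal $\frac14e^{-2A}\theta(z)\rho_i$-separated set $E_{i,z}\subset Y_i$. Then
\begin{equation}\label{netsize}
|E_{i,z}|\le C\theta(z)^{-s}\le Ce^{sA\tau}.
\end{equation}
None of these sets is random. Define the random variable
\[
L_z=\#\{(i,w):\ i\in I(z),\ w\in E_{i,z},\ Gw\in B_{t+\tau}(z,3)\}.
\]

We claim that the load of $(G,r')$ is at most $\max_zL_z$. Every unit ball of $d_{t+\tau}$ lies in some $B_{t+\tau}(z,2)$ with $z\in\mathcal Z$. Let $Gy\in B_{t+\tau}(z,2)$, and choose $i$ with $y\in Y_i$. Then $i\in I(z)$, and $\theta(Gy)\ge e^{-2A}\theta(z)$ by \eqref{distortion}. So some $w\in E_{i,z}$ has $|y-w|\le r'(y)/200$. Since $(G,r')$ is a state, $Gw\in B_{t+\tau}(z,3)$. Two points which are $r'$-apart cannot give the same $w$. This proves the claim.

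For $z'\in B_{t+\tau}(z,3)$, the definition of a rate and \eqref{distortion} give
\[
\int_t^{t+\tau}\tr S(z',u)\,du\ge \epsilon\tau-s\log\theta(z)-3sA .
\]
With \eqref{bishop}, this shows that
\[
\vol_t\bigl(B_{t+\tau}(z,3)\bigr)\le Ce^{-\epsilon\tau}\theta(z)^s .
\]
By Lemma \ref{basic} and \eqref{netsize}, the powers of $\theta(z)$ cancel in the expectation, and $\mathbb E L_z\le Ce^{-\epsilon\tau}M$. Fix $\tau=\tau_1$ so that this is at most $M/4$. The choice does not depend on $M$.

The variable $L_z$ depends on at most $CM$ of the $q_j$. Changing one $q_j$ affects at most $C$ cells, so it changes $L_z$ by at most $Ce^{sA\tau_1}$. By Lemma \ref{mcdiarmid},
\[
\mathbb P(L_z>M/2)\le\exp\bigl(-c\,e^{-2sA\tau_1}M\bigr).
\]
If $L_z$ and $L_{z'}$ depend on a common $q_j$, then $d_t(z,z')\le C$. The set $\mathcal Z$ is $e^{-2b\tau_1}$-separated for $d_t$. So by \eqref{bishop}, for given $z$ there are at most $Ce^{2b(n-1)\tau_1}$ such $z'$. This bound is independent of $M$. For $M$ large, Lemma \ref{lll} therefore gives a choice of the $q_i$ with all $L_z\le M/2$.
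\end{proof}

\begin{lemma}[Separation Lemma]\label{separate}
Suppose $2s<n-1$. For every $M$ there is a $\delta>0$ with the following property. If $(F,r)$ is a state at time $t$ of load at most $M$, then for some choice of the $q_i$,
\[
d_t(Gx,Gy)\ge\delta\quad\text{whenever }|x-y|>r(x).
\]
\end{lemma}

\begin{proof}
If $i,j$ are neighbors, $x\in Y_i$ and $y\in Y_j$, then $|x-y|\le5\rho_i+5\rho_j<r(x)$ by (F1). So it is enough to avoid, for all non-neighbors $i,j$, the event that $G(Y_i)$ and $G(Y_j)$ come within $d_t$-distance $\delta$ of each other. For $\delta\le1$, we need only consider pairs with $d_t(Fx_i,Fx_j)\le2C_1+2$.

Choose a $\delta\rho_i$-net in $Y_i$ and a $\delta\rho_j$-net in $Y_j$, each with at most $C\delta^{-s}$ points. If the event occurs, Lemma \ref{basic} gives net points $w\in Y_i$ and $w'\in Y_j$ with $d_t(Gw,Gw')\le C\delta$. The point $Gw'$ does not depend on $q_i$. Condition on all the other variables. By Lemma \ref{basic} and \eqref{bishop}, a given pair $w,w'$ has this property with probability at most $C\delta^{n-1}$. So the event has probability at most $C\delta^{n-1-2s}$.

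Each event depends on at most $C$ variables. By (F3), each variable is involved in at most $CM$ events. Lemma \ref{lll} applies once $\delta$ is small in terms of $M$.
\end{proof}

\section{Applications to embeddings}\label{apps}

\begin{theorem}\label{boundary}
Suppose $X\in\Had(n,b)$, $n\ge3$, has an $s$-rate $a$, where $2s<n-1$. Then every compact $s$-homogeneous space $Y$ has a power quasisymmetric embedding $F\colon Y\to\partial X$. If $a$ is constant, we can arrange that
\[
(Fx|Fy)=-\tfrac1a\log|x-y|+O(1).
\]
\end{theorem}

\begin{proof}
We may assume $\diam Y>0$. A constant map $F_0$ and the constant function $r_0=\diam Y$ form a state at time $t_0$. Enlarge $M_0$ so that this state has load at most $M_0$. Let $\delta$ be given by Lemma \ref{separate} for $M=M_0$. Choose $\tau_2\ge\tau_0$ with $2C_1e^{-\tau_2}\le\delta/4$. Then choose $N$ with $2^N\ge Ce^{sA\tau_2}$, where $C$ is the constant of Lemma \ref{advance}. Put $T=\tau_2+N\tau_1$ and $t_j=t_0+jT$.

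Suppose we have a state $(F_j,r_j)$ at time $t_j$, of load at most $M_0$. Let $G_j$ be the perturbation given by the Separation Lemma. Lemma \ref{advance}, with $\tau=\tau_2$, makes it into a state at time $t_j+\tau_2$ of load at most $2^NM_0$. Now apply the Spreading Lemma $N$ times. The result is a state $(F_{j+1},r_{j+1})$ at time $t_{j+1}$, again of load at most $M_0$. By construction,
\begin{equation}\label{scales}
e^{-AT}\le r_{j+1}/r_j\le e^{-T}.
\end{equation}

Each perturbation moves points by at most $C_1$ in the metric of its own time, and these times are at least $1$ apart. So by \eqref{expand} the maps converge uniformly to a map $F$, and
\[
d_{t_j}(F,F_j)\le2C_1,\qquad d_{t_j}(F,G_j)\le2C_1e^{-\tau_2}\le\delta/4 .
\]
It follows that
\begin{align*}
|x-y|\le r_j(x)&\ \Longrightarrow\ d_{t_j}(Fx,Fy)\le1+4C_1,\\
|x-y|> r_j(x)&\ \Longrightarrow\ d_{t_j}(Fx,Fy)\ge\delta/2 .
\end{align*}
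For $x\ne y$, let $j(x,y)$ be the largest $j$ with $|x-y|\le r_j(x)$. Use the first implication at $j(x,y)$ and the second at $j(x,y)+1$. Lemma \ref{product} gives
\[
(Fx|Fy)=Tj(x,y)+O(1).
\]
Let $u=|x-y|/|x-z|$. By \eqref{scales}, up to a bounded error, $T(j(x,y)-j(x,z))$ lies between $\log(1/u)$ and $A^{-1}\log(1/u)$. So $F$ is a power quasisymmetry. If $a$ is constant, then $r_j=r_0e^{-ajT}$, which gives the last statement.
\end{proof}

\begin{theorem}\label{rough}
Let $X\in\Had(n,b)$ and $2\le k\le n/2$, and let $b<a<(n-1)/(k-1)$. Then there is a map $f\colon\HH^k_a\to X$ with
\[
\sup_{x,y}\,\bigl|\dist(fx,fy)-\dist(x,y)\bigr|<\infty .
\]
The closed convex hull of its image is at finite Gromov--Hausdorff distance from $\HH^k_a$.
\end{theorem}

\begin{proof}
Take $Y=\mathbb S^{k-1}$ and $s=k-1$, so that $2s<n-1$. By Lemma \ref{rates}, $a$ is an $s$-rate. By \eqref{model}, the embedding of Theorem \ref{boundary} preserves Gromov products up to a bounded error. Theorem \ref{extension} now gives $f$.

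The image of $f$ is quasiconvex, by the Morse lemma. In a pinched Hadamard manifold, the convex hull of a quasiconvex set lies within bounded distance of the set. This is a theorem of Bowditch \cite[\S2.5]{Bow}, based on work of Anderson \cite{An}.
\end{proof}

\begin{theorem}\label{quasi}
Let $X\in\Had(n,b)$, $n\ge3$.
\begin{enumerate}
\item If $2\le k\le n/2$ and $(k-2)b<n-2$, then $\HH^k$ embeds quasi-isometrically in $X$.
\item Every non-elementary hyperbolic group of conformal dimension less than $\min\{1+(n-2)/b,\ (n-1)/2\}$ embeds quasi-isometrically in $X$.
\end{enumerate}
If $\nabla\Rm$ is bounded, for instance if $X$ covers a closed manifold, then the pinching conditions can be weakened. It is enough that $k-1<q(X)$ in (1), and $1+(n-2)/b$ can be replaced by $q(X)$ in (2).
\end{theorem}

\begin{proof}
In both cases the boundary of the source is power quasisymmetric to a compact $s$-homogeneous space, with $2s<n-1$ and $s<1+(n-2)/b$. (For the last statement, $s<q(X)$.) If $\nabla\Rm$ is bounded, apply \eqref{q}, Lemma \ref{rates}, Theorem \ref{boundary} and Theorem \ref{extension}.

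In general, choose $b'>b$ with $s<1+(n-2)/b'$, and run the Ricci flow for a short time. By Shi \cite{Shi}, the new metric is bi-Lipschitz to the old one and has bounded $\nabla\Rm$. By Kapovitch \cite{Kap}, its upper and lower sectional curvature bounds tend to the original ones as the time tends to $0$. After rescaling, the new manifold lies in $\Had(n,b')$, and the previous case applies to it.
\end{proof}

\section{Three estimates}\label{estimates}

The first two are standard.

\begin{lemma}[McDiarmid \cite{McD}]\label{mcdiarmid}
Let $L$ be a function of $m$ independent random variables which changes by at most $w$ when one of them is changed. Then $\mathbb P(L\ge\mathbb EL+u)\le\exp(-2u^2/mw^2)$ for $u>0$.
\end{lemma}

\begin{lemma}[Lov\'asz local lemma \cite{AS}]\label{lll}
Consider finitely many events, each determined by some of a family of independent random variables. Suppose each event has probability at most $p$, and shares variables with at most $\Delta$ others. If $ep(\Delta+1)\le1$, then with positive probability none of them occurs.
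\end{lemma}

\begin{lemma}\label{riccati}
If $X\in\Had(n,b)$ has bounded $\nabla\Rm$, then $\|S(\cdot,t)\|$ is Lipschitz for $d_t$, uniformly in $t\ge1$.
\end{lemma}

\begin{proof}
Let $\nu$ be the unit radial field. Regard $S=\nabla\nu$ as a nonnegative symmetric endomorphism of $TX$. It satisfies $\nabla_\nu S+S^2+R_\nu=0$, where $R_\nu=\Rm(\cdot,\nu)\nu$. Let $J$ be the Jacobi field along $\gamma_z$ obtained by varying $z$, so that $[\nu,J]=0$. Put $U=\nabla_JS$. Differentiating the Riccati equation gives
\[
\nabla_\nu U=-US-SU-\nabla_JR_\nu+[\Rm(\nu,J),S].
\]
For $t\ge1$ the last two terms are $O(|J|)$, since $\Rm$, $\nabla\Rm$ and $S$ are bounded and $\nabla_J\nu=SJ$. In the Hilbert--Schmidt inner product, $\langle US+SU,U\rangle\ge0$. Hence $|U|'\le C|J|$. By compactness $|U(1)|\le C|J(1)|$. Also $|J(u)|\le e^{u-t}|J(t)|$ for $u\le t$. Integrating, we get $|U(t)|\le C|J(t)|$.
\end{proof}

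\section{Explicit examples: the bounds are sharp}\label{examples}

In this section we prove the converses of Theorem \ref{rough} and Theorem \ref{quasi}(1).

\begin{theorem}\label{sharp}
Let $2\le k<n$ and $b\ge1$.
\begin{enumerate}
\item If $(k-2)b\ge n-2$, there is an $X\in\Had(n,b)$ in which $\HH^k$ does not embed quasi-isometrically.
\item If $(k-1)b\ge n-1$, there is an $X\in\Had(n,b)$ in which no $\HH^k_a$ embeds roughly isometrically.
\end{enumerate}
\end{theorem}

\subsection{The manifolds}
Let $\kappa_1,\dots,\kappa_{n-1}\colon\RR\to[1,b]$ be smooth functions, equal to $1$ for $t\le0$. Let $f_i$ solve $f_i''=\kappa_i^2f_i$, with $f_i=e^t$ for $t\le0$. Let $X$ be $\RR\times\RR^{n-1}$ with the complete metric
\[
dt^2+\sum_if_i(t)^2dx_i^2 .
\]
The function $\lambda_i=f_i'/f_i$ satisfies $\lambda_i'=\kappa_i^2-\lambda_i^2$. So it stays in $[1,b]$, and it approaches $\kappa_i$ exponentially fast on intervals where $\kappa_i$ is constant. The coordinate planes diagonalize the curvature operator, and their curvatures are $-\kappa_i^2$ and $-\lambda_i\lambda_j$. Hence $X\in\Had(n,b)$.

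Fix times $T_j\ge0$ with $T_{j+1}\ge T_j+2$ and $T_j/T_{j+1}\to0$. We will take each $\kappa_i$ equal to a constant $\kappa_{ij}\in\{1,b\}$ on $[T_j+1,T_{j+1}]$. Then
\begin{equation}\label{growth}
\log f_i(T_{j+1})=(\kappa_{ij}+o(1))\,T_{j+1}\qquad(j\to\infty).
\end{equation}

The vertical lines are geodesics, with a common endpoint as $t\to-\infty$. Their other endpoints identify the rest of $\partial X$ with $\RR^{n-1}$. For $x\ne y$ in $\RR^{n-1}$, put $\rho(x,y)=e^{-t}$, where $t$ solves $\max_if_i(t)|x_i-y_i|=1$. Since $\lambda_i\ge1$, this is a metric. Its closed ball of radius $e^{-t}$ is a box with half-sides $1/f_i(t)$, which we call a \emph{$t$-box}. The proof of Lemma \ref{product}, with the horospheres $\{t=\mathrm{const}\}$ in place of spheres, shows that $\rho(x,y)$ is comparable to $e^{-(x|y)}$ on bounded sets.

Put $m=k-1<n-1$, and suppose $\HH^k$ embeds quasi-isometrically in $X$. Apply Theorem \ref{extension}, and restrict the boundary map to a small cube whose image misses the exceptional point. We obtain a power quasisymmetric embedding
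\[
F\colon Q=[0,1]^m\to(\RR^{n-1},\rho).
\]
Let $\Sigma=F(Q)$, and let $N(t)$ be the largest size of an $e^{-t}$-separated subset of $\Sigma$.

\subsection{Counting boxes}
The trivial bound is $N(t)\le C\prod_i f_i(t)$. To treat the cases of equality we need slightly more.

\begin{lemma}\label{porous}
There is an $\epsilon>0$ such that $N(t)\le Ce^{-\epsilon t}\prod_if_i(t)$ for $t\ge0$.
\end{lemma}

\begin{proof}
We first claim that, for some $\sigma>0$, every $t$-box with $t\ge0$ contains a homothetic copy of itself, of ratio $\sigma$, which misses $\Sigma$.

If not, there are $t_j$-boxes $P_j$ with the following property. After $P_j$ is mapped to $[-1,1]^{n-1}$ by a translation and a diagonal matrix, $\Sigma\cap P_j$ becomes a $2/j$-dense set $E_j$ in the sup norm. Two points of $E_j$ at sup distance $u$ come from points with $u/2\le e^{t_j}\rho\le2u^{1/b}$, because $1\le\lambda_i\le b$. Consider $F^{-1}$ as a map $E_j\to\RR^m$, and rescale and translate it so that its image has diameter $1$ and contains $0$. Since $F^{-1}$ is a power quasisymmetry, these maps and their inverses satisfy H\"older bounds independent of $j$. By the Arzel\`a--Ascoli argument, a subsequence converges to a continuous injection $[-1,1]^{n-1}\to\RR^m$. This is impossible, since $m<n-1$.

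Let $\Sigma_t$ be the union of the $t$-boxes centered on $\Sigma$. Take a maximal set of points of $\Sigma$ with mutual distances greater than $2e^{-t}$. Their $t$-boxes are disjoint and lie in $\Sigma_t$. The concentric $\rho$-balls of three times the radius cover $\Sigma_t$, and their Lebesgue measure is larger by a factor of at most $3^{b(n-1)}$. Fix $v$ with $e^{-v}<\sigma/2$. By the claim, each of the disjoint boxes contains a copy of itself of ratio $\sigma/2$ which misses $\Sigma_{t+v}$. So $\vol\Sigma_{t+v}\le(1-c)\vol\Sigma_t$, and therefore $\vol\Sigma_t\le Ce^{-\epsilon t}$.

Finally, the $\rho$-balls of radius $e^{-t}/3$ around an $e^{-t}$-separated subset of $\Sigma$ are disjoint and lie in $\Sigma_t$. Each has measure at least $c/\prod_if_i(t)$.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}
(1) Let $\kappa_{ij}=b$ if $j\equiv i\pmod{n-1}$, and $\kappa_{ij}=1$ otherwise. Thus the coordinate directions take turns at being the fast one. Suppose $F$ exists.

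Fix $t\ge0$, and choose points $y_l\in Q$ whose images form a maximal $e^{-t}$-separated subset of $\Sigma$. Let $U_l$ be the preimage of the $t$-box around $Fy_l$, and put $R_l=\sup_{y\in U_l}|y-y_l|$. The $U_l$ cover $Q$. By quasisymmetry there is a $c>0$, independent of $t$ and $l$, such that $|y-y_l|\le cR_l$ implies $\rho(Fy,Fy_l)<e^{-t}/2$. So the sets $Q\cap B(y_l,cR_l)$ are disjoint, and
\[
\sum_lR_l^m\le C .
\]

Let $F_i$ be the $i$-th coordinate of $F$. On each $U_l$ it oscillates by at most $2/f_i(t)$. For $y'\in[0,1]^{m-1}$, the difference $|F_i(1,y')-F_i(0,y')|$ is therefore at most $2/f_i(t)$ times the number of $U_l$ which meet the segment $[0,1]\times\{y'\}$. Integrate over $y'$ and use H\"older's inequality:
\[
\int|F_i(1,y')-F_i(0,y')|\,dy'\le\frac{C}{f_i(t)}\sum_lR_l^{m-1}\le C\Bigl(\frac{N(t)}{f_i(t)^m}\Bigr)^{1/m}.
\]
Now take $t=T_{j+1}$, with $j\equiv i \pmod{n-1}$ and $j\to\infty$. By \eqref{growth} and Lemma \ref{porous},
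\[
\log\frac{N(t)}{f_i(t)^m}\le\bigl(b+(n-2)-mb-\epsilon+o(1)\bigr)t .
\]
The hypothesis says that $mb\ge b+n-2$, so the right side tends to $-\infty$. Thus $F_i(1,y')=F_i(0,y')$ for all $y'$. This holds for every $i$, which contradicts the injectivity of $F$.

(2) Let all the $\kappa_i$ be the same function, with $\kappa_{ij}=b$ for even $j$ and $\kappa_{ij}=1$ for odd $j$. Write $f=f_i$. Suppose $\HH^k_a$ embeds roughly isometrically in $X$. By \eqref{model} and Theorem \ref{extension}, we can choose $F$ with $\rho(Fx,Fy)$ comparable to $|x-y|^{1/a}$.

An edge of $Q$ can be cut into $Ce^{at}$ arcs whose images have $\rho$-diameter at most $e^{-t}$. So the images of its endpoints are at Euclidean distance at most $Ce^{at}/f(t)$. These images are distinct, so \eqref{growth} for even $j$ gives $a\ge b$. On the other hand, $N(t)\ge ce^{mat}$. Lemma \ref{porous} and \eqref{growth} for odd $j$ then give $ma<n-1$. Hence $(k-1)b<n-1$, contrary to the hypothesis. \qed

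\begin{corollary}
Let $n\ge4$ and $b\ge3$. The largest $k$ such that $\HH^k$ embeds quasi-isometrically in every $X\in\Had(n,b)$ is $\lceil(n-2)/b\rceil+1$. In particular, for $b\ge \max(3,n-2)$ it is $2$.
\end{corollary}

\begin{proof}
This number is the largest $k$ with $(k-2)b<n-2$. If $k=2$, then $k\le n/2$. If $k\ge3$, then $n\ge3k-3\ge2k$. In both cases $k+1<n$. Apply Theorem \ref{quasi} to $k$ and Theorem \ref{sharp} to $k+1$.
\end{proof}

The restriction $k\le n/2$ enters only through the Separation Lemma. The examples above are far from having compact quotients. This leaves two questions.

\begin{question}
Do Theorems \ref{rough} and \ref{quasi}(1) hold for $n/2<k<n$?
\end{question}

\begin{question}
Is there an $n$ such that $\HH^3$ embeds quasi-isometrically in the universal cover of every closed negatively curved $n$-manifold, whatever its pinching?
\end{question}

\begin{thebibliography}{99}

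\bibitem{AS} N. Alon and J. Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.

\bibitem{An} M. Anderson, The Dirichlet problem at infinity for manifolds of negative curvature, \emph{J. Differential Geom.} 18 (1983), 701--721.

\bibitem{As} P. Assouad, Plongements lipschitziens dans $\RR^n$, \emph{Bull. Soc. Math. France} 111 (1983), 429--448.

\bibitem{BK} M. Bonk and B. Kleiner, Quasi-hyperbolic planes in hyperbolic groups, \emph{Proc. Amer. Math. Soc.} 133 (2005), 2491--2494.

\bibitem{BS} M. Bonk and O. Schramm, Embeddings of Gromov hyperbolic spaces, \emph{Geom. Funct. Anal.} 10 (2000), 266--306.

\bibitem{Bow} B. Bowditch, Geometrical finiteness with variable negative curvature, \emph{Duke Math. J.} 77 (1995), 229--274.

\bibitem{BF} N. Brady and B. Farb, Filling-invariants at infinity for manifolds of nonpositive curvature, \emph{Trans. Amer. Math. Soc.} 350 (1998), 3393--3405.

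\bibitem{BuS} S. Buyalo and V. Schroeder, \emph{Elements of asymptotic geometry}, European Mathematical Society, 2007.

\bibitem{Dv} A. Dvoretzky, Some results on convex bodies and Banach spaces, \emph{Proc. Internat. Sympos. Linear Spaces} (Jerusalem, 1960), 123--160.

\bibitem{FS} T. Foertsch and V. Schroeder, Hyperbolic rank of products, arXiv:math/0208197.

\bibitem{GG} M. Gromov and L. Guth, Generalizations of the Kolmogorov--Barzdin embedding estimates, \emph{Duke Math. J.} 161 (2012), 2549--2603.

\bibitem{He} J. Heinonen, \emph{Lectures on analysis on metric spaces}, Springer, 2001.

\bibitem{Kap} V. Kapovitch, Curvature bounds via Ricci smoothing, \emph{Illinois J. Math.} 49 (2005), 259--263.

\bibitem{KM} B. Klartag and S. Moshe, A polynomial bound in Dvoretzky's theorem, arXiv:2610.03204.

\bibitem{MS} J. Mackay and A. Sisto, Quasi-hyperbolic planes in relatively hyperbolic groups, arXiv:1111.2499.

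\bibitem{McD} C. McDiarmid, On the method of bounded differences, \emph{Surveys in combinatorics}, Cambridge Univ. Press, 1989, 148--188.

\bibitem{Mil} V. Milman, A new proof of A. Dvoretzky's theorem on cross-sections of convex bodies, \emph{Funct. Anal. Appl.} 5 (1971), 288--295.

\bibitem{NN} A. Naor and O. Neiman, Assouad's theorem with dimension independent of the snowflaking, \emph{Rev. Mat. Iberoam.} 28 (2012), 1123--1142.

\bibitem{Pa1} P. Pansu, Dimension conforme et sph\`ere \`a l'infini des vari\'et\'es \`a courbure n\'egative, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 14 (1989), 177--212.

\bibitem{Pa2} P. Pansu, Cohomologie $L^p$ et pincement, \emph{Comment. Math. Helv.} 83 (2008), 327--357.

\bibitem{Riv} I. Rivin, Asymptotics of convex sets in $\mathbb E^n$ and $\HH^n$, arXiv preprint, 2008.

\bibitem{Shi} W.-X. Shi, Deforming the metric on complete Riemannian manifolds, \emph{J. Differential Geom.} 30 (1989), 223--301.

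\bibitem{Ty} J. Tyson, Quasiconformality and quasisymmetry in metric measure spaces, \emph{Ann. Acad. Sci. Fenn. Math.} 23 (1998), 525--548.

\end{thebibliography}

\end{document}
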